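\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A slowly moving ball stabilizes the waves\\ of every compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

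\begin{abstract}
Let $(M,g)$ be any compact connected Riemannian manifold, with or without boundary, and let $\e,v>0$ be arbitrarily small. We prove that a ball of radius $\e$ can be moved at speed at most $v$ in such a way that a damping carried by the ball makes all waves decay exponentially, with an arbitrarily small loss of derivatives. The same ball observes all waves of frequency at most $\lambda$ in time $O(\log\lambda)$. This holds even when no such ball catches all geodesics, and it extends to bounded measurable coefficients and to subelliptic operators. The observability estimate also holds for a small patch sliding along the connected boundary of a Euclidean domain. The logarithm is optimal: on a closed manifold, for every $v$ and every radius except possibly one, the best observation time at frequency $\lambda$ is either bounded or of exact order $\log \lambda$. Finally, we show that one slowly moving ball stabilizes all finite energy solutions of the defocusing cubic wave equation on any compact three-dimensional manifold.
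\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{s:intro}

A small fixed ball is a poor place from which to observe or damp waves. If a geodesic stays away from it, observability fails, and the energy of smooth damped waves may decay only logarithmically in time \cite{Leb,Bur}. Le Rousseau, Lebeau, Terpolilli and Tr\'elat \cite{LLTT} extended the geometric control condition of \cite{BLR} to moving regions: such a region observes waves when it meets every geodesic. Letrouit \cite{Let} then asked what can be gained when the region is a small ball which moves slowly.

Throughout, $(M,g)$ is a smooth connected compact Riemannian manifold of dimension $n\geq1$, possibly with smooth boundary. A \emph{$v$-path} is a $v$-Lipschitz map $t\mapsto x(t)$ from an interval to $M$. Given $\e>0$, we write $\omega(t)=B_g(x(t),\e)$. The question of \cite{Let} is geometric.

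\begin{quote}
\textbf{(P1):} Is there a $v$-path on some interval $[0,T]$ such that every generalized geodesic $y$ of speed $1$ satisfies $y(t)\in\omega(t)$ for some $t\in[0,T]$?
\end{quote}

Letrouit proved that the answer is positive for all $\e$ and $v$ under a recurrence condition on the geodesics. He also proved that it is negative for small $\e$ and $v$ in a planar domain with three convex obstacles. Catching geodesics therefore cannot be a general method of control. We do not decide here which manifolds give a positive answer to (P1). We address the question which motivates it.

\begin{quote}
\textbf{(P2):} On an arbitrary manifold, and for arbitrarily small $\e$ and $v$, how well can waves be observed and damped from $\omega(t)$?
\end{quote}

We show that, up to constants and a logarithm of the frequency, a suitable moving ball always does as well as the whole manifold, and that this logarithm cannot be removed.

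\paragraph{Role of the frequency.} If the ball picks its successive destinations at random, the energy of any given damped wave decays exponentially on average. The difficulty is to treat all waves with one path. For geodesics this can be impossible, because the number of distinguishable trajectories may grow exponentially with time. For waves of frequency at most $\lambda$, linearity reduces the task to a basis, whose size is polynomial in $\lambda$ and does not grow with time. A time of order $\log\lambda$ is then enough.

\paragraph{Setting.} Let $P$ be a nonnegative self-adjoint operator on $L^2(M)$ such that
\begin{quote}
\textbf{(W)}\quad $\Tr\,(1+P)^{-d}<\infty$ for some $d\geq 1$.
\end{quote}
The main example is $P=-\Delta_g$, with Dirichlet or Neumann conditions if $\partial M\neq\emptyset$. The \emph{state} of a function $u(t)$ is
\[
w(t)=(P^{1/2}u(t),\partial_tu(t))\in\cH:=(\ker P)^\perp\times L^2(M).
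\]
Its energy is $\|w(t)\|^2$, and it determines $u(t)$ modulo $\ker P$. We let $\Lambda=(1+P)^{1/2}$ act on both components, and we set $\cH^\sigma=D(\Lambda^\sigma)$ and $\|w\|_\sigma=\|\Lambda^\sigma w\|$. For the Laplacian, this is the $H^{1+\sigma}\times H^\sigma$ regularity of $(u,\partial_tu)$. We say that $w$ has frequencies in $J\subset\R$ if it belongs to the range of $\mathbf 1_J(P^{1/2})$. We consider the free and the damped equations
\begin{align}
\partial_t^2u+Pu&=0,\label{e:free}\\
\partial_t^2u+Pu+a(t)\partial_tu&=0.\label{e:damped}
\end{align}

\begin{definition}
An $\e$-profile is a bounded Borel function $\chi:[0,\infty)\to[0,\infty)$ which vanishes on $[\e,\infty)$ and is bounded below by a positive constant near $0$. The damping associated with $\chi$ and with a path $x$ is $a(t)=\chi(\dist(\cdot,x(t)))$. It vanishes outside $\omega(t)$.
\end{definition}

\paragraph{Organization of the paper.} Section \ref{s:main} states the main theorem and compares it with earlier work. Section \ref{s:ex} describes the settings it covers, and Section \ref{s:opt} shows that it is optimal. Section \ref{s:app} gives applications to control and to the cubic wave equation. The proofs are in Section \ref{s:proofs} and Appendix \ref{a:hyp}.

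\subsection{Main result}\label{s:main}

\begin{theorem}\label{t:main}
Assume \emph{(W)}. Let $\e,v>0$ and let $\chi$ be an $\e$-profile. There exist a $v$-path $x:[0,\infty)\to M$ and constants $C,\gamma>0$ with the following properties.
\begin{enumerate}[(i)]
\item For all $\sigma\in[0,1]$, every solution of \eqref{e:damped} with $w(0)\in\cH^\sigma$ satisfies
\begin{equation}\label{e:decay}
\|w(t)\|\leq Ce^{-\gamma\sigma t}\|w(0)\|_\sigma,\qquad t\geq0 .
\end{equation}
\item For all $t_0\geq0$ and $T>0$, every solution of \eqref{e:free} satisfies
\begin{equation}\label{e:obs}
\gamma T\,\|w(0)\|^2\leq\int_{t_0}^{t_0+T}\!\!\int_{\omega(t)}|\partial_tu|^2+C\,\big\langle\log(2\Lambda)\,w(0),w(0)\big\rangle .
\end{equation}
\end{enumerate}
Moreover, there is a random $v$-path, whose law does not depend on $P$, which almost surely satisfies (i), and (ii) for $t_0=0$, with a deterministic $\gamma$ and a random $C$.
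\end{theorem}

By density, (i) implies that every finite energy solution of \eqref{e:damped} tends to $0$. By (ii), there is $C'$ such that, for $\lambda\geq2$ and for free waves with frequencies in $[0,\lambda]$,
\begin{equation}\label{e:obslow}
\frac1T\int_0^T\!\!\int_{\omega(t)}|\partial_tu|^2\geq\frac\gamma2\,\|w(0)\|^2\qquad\text{whenever }T\geq C'\log\lambda .
\end{equation}
The path and the constants do not depend on $\lambda$. The last assertion of the theorem means that the ball can be steered without knowing the medium.

\smallskip

For a fixed damping region, the logarithmic decay of \cite{Leb,Bur} is the best possible in arbitrary geometry. Exponential decay with a loss of derivatives is known under hyperbolicity assumptions, such as a pressure condition \cite{Sch} or an Anosov geodesic flow on a surface \cite{Jin,DJN}. For time-dependent damping, Kleinhenz \cite{Kle} showed that exponential decay without loss is equivalent to a time-dependent geometric control condition, which a slow ball cannot satisfy in the domain of \cite{Let}. Theorem \ref{t:main} makes no assumption on the geodesics, and it applies in particular to that domain.

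The closest work on observation without geometric control is that of de Hoop, Kykk\"anen and Tr\'elat \cite{HKT}. They use the fact, which we also use, that a full observation is an average of localized ones. By switching between the localized observations on larger and larger spectral windows, they recover the energy in the Ces\`aro sense as time tends to infinity. To our knowledge, neither a logarithmic observation time nor exponential decay was known in general for a small region of bounded speed.

\smallskip

Several ingredients of the proof come from elsewhere. We compare damped and free waves as Haraux does \cite{Har}. Contraction on average underlies the randomized Kaczmarz method \cite{SV}, and trading regularity for almost sure decay is familiar in random mixing \cite{BBP}. For (ii) we use the trace exponential of Ahlswede and Winter \cite{AW}, and we choose the path greedily in the manner of Wigderson and Xiao \cite{WX}.

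\subsection{Examples, and observation from the boundary}\label{s:ex}

By Weyl's law and the min-max principle, (W) holds for the following operators.
\begin{itemize}
\item The Dirichlet and Neumann Laplacians. No assumption on the order of contact of geodesics with $\partial M$ is needed.
\item Operators $-\operatorname{div}(c\nabla\,\cdot)$, where $c$ is a bounded measurable symmetric tensor, bounded below by a positive constant. Here eigenfunctions may vanish on open sets \cite{Fil}, so a fixed ball may leave some waves undamped forever.
\item Sub-Laplacians on closed manifolds satisfying H\"ormander's condition. For these, exact observability from fixed regions fails under very general assumptions \cite{Let2}.
\end{itemize}

The method also covers a sensor confined to the boundary.

\begin{theorem}\label{t:bdry}
Let $\Omega\subset\R^n$, $n\geq2$, be a smooth bounded domain with connected boundary, and let $P$ be its Dirichlet Laplacian. For all $\e,v>0$ there is a $v$-path in $\partial\Omega$ such that \eqref{e:obs} holds with $\int_{\omega(t)}|\partial_tu|^2$ replaced by $\int_{\Gamma(t)}|\partial_\nu u|^2$, where $\Gamma(t)$ is the ball of $\partial\Omega$ of center $x(t)$ and radius $\e$.
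\end{theorem}

\subsection{The logarithm cannot be removed}\label{s:opt}

In this section $\partial M=\emptyset$ and $P=-\Delta_g$. Let $T_{\e,v}(\lambda)$ be the infimum of the times $T$ for which some $v$-path satisfies
\[
\int_0^T\!\!\int_{\omega(t)}|\partial_tu|^2\geq\|w(0)\|^2
\]
for all solutions of \eqref{e:free} with frequencies in $(0,\lambda]$. Let $\e_*(v)\geq0$ be the infimum of the radii $\e$ for which (P1) has a positive answer at speed $v$.

\begin{theorem}\label{t:opt}
Let $\e,v>0$.
\begin{enumerate}[(i)]
\item If $\e>\e_*(v)$, then $T_{\e,v}(\lambda)$ is bounded.
\item If $\e<\e_*(v)$, there are $c,C>0$ such that
\[
c\log\lambda\leq T_{\e,v}(\lambda)\leq C\log\lambda\qquad\text{for all large }\lambda .
\]
Moreover, for any $v$-path, any $\e$-profile and any $\sigma\geq 0$, a bound $\|w(t)\|\leq C'e^{-\rho t}\|w(0)\|_\sigma$ for all solutions of \eqref{e:damped} forces $\rho\leq\sigma/c$.
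\end{enumerate}
\end{theorem}

Thus, away from one critical radius, the answer to (P1) only decides between a bounded time and a logarithmic time. In case (ii), the linear dependence of the rate on $\sigma$ in \eqref{e:decay} is also optimal. This case occurs in every dimension $n\geq 2$.

\begin{proposition}\label{p:hyp}
If $M$ is closed of dimension $n\geq2$ with constant curvature $-1$, then $\e_*(v)>0$ for $v\leq1/2$.
\end{proposition}

\subsection{Applications to control and to the cubic wave equation}\label{s:app}

We first consider the controlled equation $\partial_t^2u+Pu=\mathbf 1_{\omega(t)}f$.

\begin{corollary}\label{c:control}
For the path of Theorem \ref{t:main}, there is $C>0$ such that the following holds for all $w_0,w_1\in\cH$.
\begin{enumerate}[(i)]
\item If $\lambda\geq2$ and $T\geq C\log\lambda$, a control with $\|f\|_{L^2}\leq CT^{-1/2}(\|w_0\|+\|w_1\|)$ steers $w_0$ in time $T$ to a state which agrees with $w_1$ at all frequencies in $[0,\lambda]$.
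\item If $\sigma\in(0,1]$, $w_0,w_1\in\cH^\sigma$, $\delta\in(0,1/2)$ and $T\geq C\sigma^{-1}\log(1/\delta)$, a control with $\|f\|_{L^2}\leq C(\|w_0\|+\|w_1\|)$ steers $w_0$ in time $T$ to a state satisfying
\[
\|w(T)-w_1\|\leq\delta\,(\|w_0\|_\sigma+\|w_1\|_\sigma).
\]
\end{enumerate}
\end{corollary}

For comparison, with a fixed region, a fixed time and $\sigma=1$, the general bound for the cost of precision $\delta$ is $e^{C/\delta}$ \cite{LL}.

\smallskip

Now let $n=3$ and $P=-\Delta_g+\alpha$ with $\alpha\geq0$. We impose Dirichlet conditions if $\partial M\neq\emptyset$, and we assume $\alpha>0$ if $\partial M=\emptyset$. We consider real solutions of
\begin{equation}\label{e:nlw}
\partial_t^2u+Pu+u^3+a(t)\partial_tu=0 .
\end{equation}

\begin{theorem}\label{t:nlw}
Let $\e,v>0$ and let $\chi$ be a Lipschitz $\e$-profile. There is a $v$-path such that every finite energy solution of \eqref{e:nlw} tends to $0$ in $\cH$. Moreover, for every $\sigma>0$ there is $\rho_\sigma>0$ such that, for all $R>0$,
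\[
\|w(0)\|_\sigma\leq R\quad\Longrightarrow\quad\|w(t)\|\leq C_{R,\sigma}\,e^{-\rho_\sigma t}\quad\text{for all } t\geq0 .
\]
\end{theorem}

Joly and Laurent \cite{JL2} obtained the first nonlinear stabilization results without geometric control. They assume an integrable linear decay rate, which a fixed damping provides only in special geometries. We follow their scheme of compactness and unique continuation. Analyticity in time is obtained by the finite-dimensional reduction of Hale and Raugel \cite{HR}, which was applied to unique continuation in \cite{JL1,LLo}. Our equation is not autonomous, and we replace invariance under time translations by the use of a second, smaller damping.

\section{Proofs}\label{s:proofs}

\subsection{Construction of the path}\label{s:constr}

Equation \eqref{e:damped} reads $w'=Aw-B(t)w$, where
\[
A=\begin{pmatrix}0&P^{1/2}\\-P^{1/2}&0\end{pmatrix},\qquad B(t)=\begin{pmatrix}0&0\\0&a(t)\end{pmatrix}.
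\]
The operator $A$ is skew-adjoint on $\cH$ and commutes with $\Lambda$. The family $B(t)$ is strongly measurable, and $0\leq B(t)\leq\beta:=\sup\chi$. Duhamel's formula therefore defines a propagator $U(t,t')$. It is a contraction for $t\geq t'$, since
\begin{equation}\label{e:energy}
\|w(t')\|^2-\|w(t)\|^2=2\int_{t'}^t\|B(s)^{1/2}w(s)\|^2\,ds .
\end{equation}

We shall use that there is $\kappa\in(0,1/2]$ such that all free waves satisfy
\begin{equation}\label{e:full}
\int_{t_0}^{t_0+1}\|\partial_tu\|_{L^2(M)}^2\,dt\geq\kappa\,\|w(0)\|^2,\qquad t_0\in\R .
\end{equation}
Indeed, it suffices to check this on each vector of an orthonormal eigenbasis of $P$. On $\ker P$ it is clear. For an eigenvalue $\mu^2>0$, the coefficient of $\partial_tu$ is $c_+e^{i\mu t}+c_-e^{-i\mu t}$ and the energy is $2(|c_+|^2+|c_-|^2)$. The integral is at least $(1-|\sin\mu|/\mu)(|c_+|^2+|c_-|^2)$. By (W), the positive eigenvalues are bounded away from $0$, and \eqref{e:full} follows.

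\smallskip

Choose $r,b>0$ such that $\chi\geq b$ on $[0,4r]$; in particular $4r<\e$. Cover $M$ by balls $B_j=B_g(x_j,r)$, $1\leq j\leq m$, and set
\[
L=1+(m+1)\diam(M)/v .
\]
For each pair $(i,j)$, fix a $v$-path $c_{ij}:[0,L]\to M$ which starts at $x_i$, passes through all the points $x_1,\dots,x_m$, and rests at $x_j$ during $[L-1,L]$. (The visit to all the points is used only for Theorem \ref{t:nlw}.) An \emph{itinerary} is a sequence $(i_k)_{k\geq0}$ in $\{1,\dots,m\}$. It defines a $v$-path by
\[
x(kL+t)=c_{i_ki_{k+1}}(t),\qquad 0\leq t\leq L .
\]
Then $U((k+1)L,kL)=V_{i_ki_{k+1}}$, where $V_{ij}$ is the propagator over $[0,L]$ along $c_{ij}$.

\begin{lemma}\label{l:mean}
Set $p=2b\kappa\,m^{-1}(1+\beta L)^{-2}\in(0,1)$. For all $i$ and all $w_0\in\cH$,
\[
\frac1m\sum_{j=1}^m\|V_{ij}w_0\|^2\leq(1-p)\|w_0\|^2 .
\]
Only the lower bound $\chi\geq b$ on $[0,r)$ is needed here.
\end{lemma}

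\begin{proof}
Fix $j$. Let $w$ be the damped solution along $c_{ij}$ with initial state $w_0$, and let $\varphi(t)=e^{tA}w_0$. We have $\varphi(t)-w(t)=\int_0^te^{(t-s)A}B(s)w(s)\,ds$. With norms taken in $L^2(0,L;\cH)$, this gives $\|B^{1/2}(\varphi-w)\|\leq\beta L\|B^{1/2}w\|$, and hence
\[
\|B^{1/2}\varphi\|\leq(1+\beta L)\|B^{1/2}w\| .
\]
Let $u$ be the free wave with state $\varphi$. By \eqref{e:energy},
\[
\|w_0\|^2-\|V_{ij}w_0\|^2\geq\frac{2b}{(1+\beta L)^2}\int_{L-1}^L\int_{B_j}|\partial_tu|^2 .
\]
The wave $u$ does not depend on $j$, and the balls $B_j$ cover $M$. We sum over $j$ and apply \eqref{e:full}.
\end{proof}

We call \emph{potential} a family of numbers $S(l,k)\geq0$, $0\leq l\leq k$, where $S(l,k)$ is a function of $i_l,\dots,i_k$, such that for some $Z>0$ and $p\in(0,1)$,
\begin{equation}\label{e:pot}
S(k,k)\leq Z,\qquad\frac1m\sum_{i_{k+1}=1}^mS(l,k+1)\leq(1-p)\,S(l,k).
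\end{equation}

\begin{lemma}\label{l:select}
Given finitely many potentials, there are an itinerary and $C,\eta>0$ such that each of them satisfies
\begin{equation}\label{e:select}
S(l,k)\leq Ce^{-\eta(k-l)}\qquad\text{for all }0\leq l\leq k .
\end{equation}
If instead the $i_k$ are independent and uniformly distributed, then \eqref{e:select} holds almost surely for $l=0$, with the same $\eta$ and a random $C$.
\end{lemma}

\begin{proof}
A finite sum of potentials is a potential, so it suffices to treat one. Set $\eta=p/2$ and
\[
\Phi_k=\sum_{l=0}^ke^{\eta(k-l)}S(l,k).
\]
Since $e^\eta(1-p)\leq e^{-\eta}$, the average of $\Phi_{k+1}$ over $i_{k+1}$ is at most $e^{-\eta}\Phi_k+Z$. Choose $i_0$ arbitrarily, and at each step choose $i_{k+1}$ so as to minimize $\Phi_{k+1}$. By induction $\Phi_k\leq Z/(1-e^{-\eta})$, which gives \eqref{e:select}.

For a random itinerary, $\mathbb E\,S(0,k)\leq Z(1-p)^k$. Hence $\sum_ke^{\eta k}S(0,k)$ has finite expectation and is almost surely finite.
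\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:proofmain}

By (W), the trace $Z=\Tr_{\cH}\Lambda^{-2d}$ is finite. We define two potentials and apply Lemma \ref{l:select} to both. The assertion on random paths follows from the same computations with $l=0$.

\paragraph{Decay.} Let $(e_\nu)$ be an orthonormal basis of $\cH$, and set
\[
S_\chi(l,k)=\sum_\nu\|U(kL,lL)\Lambda^{-d}e_\nu\|^2 .
\]
Then $S_\chi(k,k)=Z$. Applying Lemma \ref{l:mean} to each term shows that $S_\chi$ is a potential. It is the square of the Hilbert--Schmidt norm of $U(kL,lL)\Lambda^{-d}$, which dominates the operator norm. Since the propagators are contractions, \eqref{e:select} gives
\[
\|U(t,lL)\|_{\cH^d\to\cH}\leq Ce^{-\eta(t-lL)/(2L)},\qquad t\geq lL .
\]
We interpolate this with $\|U(t,lL)\|_{\cH\to\cH}\leq1$. With $\gamma=\eta/(2Ld)$, we obtain
\begin{equation}\label{e:unif}
\|U(t,lL)\|_{\cH^\sigma\to\cH}\leq Ce^{-\gamma\sigma(t-lL)},\qquad \sigma\in[0,1],\quad l\geq0,\quad t\geq lL .
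\end{equation}
The case $l=0$ is (i).

\paragraph{Observation.} Define self-adjoint operators $G_j$ on $\cH$ by
\[
\langle G_jw_0,w_0\rangle=\int_{L-1}^L\int_{B_j}|\partial_tu|^2,
\]
where $u$ is the free wave with initial state $w_0$. By conservation of energy and \eqref{e:full},
\begin{equation}\label{e:G}
0\leq G_j\leq1,\qquad\sum_{j=1}^mG_j\geq\kappa .
\end{equation}
The operators $G_j^{(k)}=e^{-kLA}G_je^{kLA}$ also satisfy \eqref{e:G}. Set
\[
K(l,k)=2d\log\Lambda+\sum_{\nu=l}^{k-1}G^{(\nu)}_{i_{\nu+1}},\qquad S'(l,k)=\Tr e^{-K(l,k)} .
\]
Then $S'(k,k)=Z$. We use the Golden--Thompson inequality \cite[Chapter 8]{Sim}: if $K$ is self-adjoint and bounded below with $\Tr e^{-K}<\infty$, and $G$ is bounded and self-adjoint, then $\Tr e^{-K-G}\leq\Tr(e^{-K}e^{-G})$. Since $e^{-s}\leq1-s/2$ on $[0,1]$, it gives
\[
\frac1m\sum_{i_{k+1}=1}^mS'(l,k+1)\leq\Tr\Big[e^{-K(l,k)}\Big(1-\frac1{2m}\sum_{j=1}^mG_j^{(k)}\Big)\Big]\leq\Big(1-\frac{\kappa}{2m}\Big)S'(l,k).
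\]
Thus $S'$ is a potential.

The lowest eigenvalue of $K(l,k)$ is at least $-\log S'(l,k)$. By \eqref{e:select}, it is therefore at least $\eta(k-l)-\log C$. Moreover, $\langle G^{(\nu)}_{i_{\nu+1}}w(0),w(0)\rangle$ is the integral of $|\partial_tu|^2$ over $[(\nu+1)L-1,(\nu+1)L]\times B_{i_{\nu+1}}$, and during this time $B_{i_{\nu+1}}\subset\omega(t)$. Hence
\[
\big(\eta(k-l)-\log C\big)\|w(0)\|^2\leq\int_{lL}^{kL}\!\!\int_{\omega(t)}|\partial_tu|^2+2d\,\langle\log\Lambda\,w(0),w(0)\rangle .
\]
If $T\geq2L$, the interval $[t_0,t_0+T]$ contains an interval $[lL,kL]$ with $k-l\geq T/L-2$, and we can take $l=0$ if $t_0=0$. Since $\log(2\Lambda)\geq\log2$, the additive constants and the case $T<2L$ are absorbed by the last term of \eqref{e:obs}. This proves (ii). \qed

\subsection{Proof of Theorem \ref{t:bdry}}

Fix $\tau>2\diam\Omega$. The multiplier method \cite[Chapter I]{Lio} gives $c_0,C_0>0$ such that all free waves satisfy
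\[
c_0\|w(0)\|^2\leq\int_0^\tau\!\!\int_{\partial\Omega}|\partial_\nu u|^2\leq C_0\|w(0)\|^2 .
\]
Cover the connected manifold $\partial\Omega$ by balls $\Gamma_j$ of radius $\e$ and centers $x_j$. Build paths in $\partial\Omega$ as in Section \ref{s:constr}, with rests of duration $\tau$ and a correspondingly larger $L$. Define
\[
\langle G_jw_0,w_0\rangle=C_0^{-1}\int_{L-\tau}^L\int_{\Gamma_j}|\partial_\nu u|^2 .
\]
Then \eqref{e:G} holds with $\kappa=c_0/C_0$. The second part of Section \ref{s:proofmain} uses no other property of the $G_j$, and it yields the result. \qed

\subsection{Proof of Theorem \ref{t:opt}}

We first prove (i). The main theorem of \cite{LLTT} states, in the case $\partial M=\emptyset$, that if an open subset of $\R\times M$ meets the graph of every unit speed geodesic over $(0,T_0)$, then it observes all waves of mean zero in any time $T>T_0$. Hence some $v$-path satisfies $\int_0^T\!\int_{\omega(t)}|\partial_tu|^2\geq c\|w(0)\|^2$ for all such waves, with $c>0$. We run through this path $\lceil1/c\rceil$ times, returning to its starting point in between. This proves (i).

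The upper bound in (ii) follows from \eqref{e:obslow}. The lower bound rests on the propagation of wave packets for logarithmic times. This is classical, and we include a short proof by a second moment estimate, in the spirit of \cite{GP}.

\begin{lemma}\label{l:packet}
Let $\delta>0$. There is $C>0$ such that, for all small $h>0$ and every unit speed geodesic $y$, some $\psi\in L^2(M)$ of norm $1$, with frequencies in $[1/(2h),2/h]$, satisfies
\[
\int_{\{\dist(\cdot,y(t))\geq\delta\}}|e^{-it\sqrt P}\psi|^2\leq Che^{Ct},\qquad t\geq0 .
\]
\end{lemma}

\begin{proof}
We use the semiclassical calculus of \cite[Chapter 14]{Zwo}, with a quantization $\Op$ which maps real symbols to symmetric operators. We may assume that $\delta$ is smaller than the injectivity radius. Let $f\in C_c^\infty((0,\infty);\R)$ satisfy $f(s)=\sqrt s$ on $[1/4,4]$. The operator $P_h=f(h^2P)$ is pseudodifferential, with principal symbol $f(|\xi|_g^2)$. The Hamiltonian flow $\phi_t$ of this symbol is generated by a compactly supported vector field, and it is the geodesic flow on $S^*M$. Let $\zeta(t)\in S^*M$ be the lift of $y(t)$.

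Let $D$ be the distance of a complete Riemannian metric on $T^*M$. Choose a smooth nondecreasing function $\theta$ with $\theta(s)=s$ near $0$, which is constant for $s\geq s_0$. If $s_0$ is small, then $q(z,\zeta)=\theta(D(z,\zeta)^2)$ is smooth on $T^*M\times S^*M$. Since the vector field is Lipschitz,
\[
\dot q(z,\zeta):=\frac{d}{dt}\Big|_{t=0}q(\phi_tz,\phi_t\zeta)\quad\text{satisfies}\quad|\dot q|\leq Cq .
\]
Up to additive constants, the functions $q(\cdot,\zeta)$ and $\dot q(\cdot,\zeta)$ form a bounded subset of $C_c^\infty(T^*M)$.

Take a normalized Gaussian coherent state at $\zeta(0)$. Apply to it a smooth spectral cutoff in $h^2P$, supported in $[1/4,4]$ and equal to $1$ near $1$. This changes it by $O(h^\infty)$, and we normalize the result to obtain $\psi$. Then $\psi(t):=e^{-it\sqrt P}\psi=e^{-itP_h/h}\psi$. Set
\[
I(t)=\langle\Op(q(\cdot,\zeta(t)))\psi(t),\psi(t)\rangle .
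\]
We have $I(0)=O(h)$, because $q(\cdot,\zeta(0))$ vanishes to second order at $\zeta(0)$. The commutator formula and the sharp G\aa rding inequality give
\[
I'(t)=\langle\Op(\dot q(\cdot,\zeta(t)))\psi(t),\psi(t)\rangle+O(h)\leq CI(t)+Ch .
\]
Hence $I(t)\leq Che^{Ct}$. Finally, let $\vartheta_t$ be a fixed smooth function of $\dist(\cdot,y(t))$, with values in $[0,1]$, equal to $0$ at distance at most $\delta/2$ and to $1$ at distance at least $\delta$. Then $\vartheta_t\leq Cq(\cdot,\zeta(t))$ on $T^*M$. The sharp G\aa rding inequality gives $\langle\vartheta_t\psi(t),\psi(t)\rangle\leq CI(t)+Ch$. All constants are uniform in $t$ and $y$, by compactness of $S^*M$.
\end{proof}

Choose $\e'$ with $\e<\e'<\e_*(v)$. Let $x$ be any $v$-path on $[0,T]$. Since (P1) fails for the radius $\e'$, some geodesic satisfies $\dist(y(t),x(t))\geq\e'$ on $[0,T]$. Apply Lemma \ref{l:packet} with $\delta=\e'-\e$ and $h=2/\lambda$. The free wave defined by $\partial_tu=2^{-1/2}e^{-it\sqrt P}\psi$ has energy $1$ and frequencies in $[\lambda/4,\lambda]$. Its observation over $[0,T]$ is at most $C\lambda^{-1}e^{CT}$. There is therefore $c>0$, independent of the path, such that
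\begin{equation}\label{e:hidden}
\int_0^{T}\!\!\int_{\omega(t)}|\partial_tu|^2\leq\lambda^{-1/2}\qquad\text{for }T\leq c\log\lambda\text{ and }\lambda\text{ large}.
\end{equation}
This proves that $T_{\e,v}(\lambda)\geq c\log\lambda$.

Now take $T=c\log\lambda$. Let $\varphi$ be the state of this free wave, and let $w$ be the damped solution with the same initial state. Then
\[
w(T)-\varphi(T)=-\int_0^TU(T,s)B(s)\varphi(s)\,ds .
\]
By \eqref{e:hidden}, this has norm at most $\beta T^{1/2}\lambda^{-1/4}$. So $\|w(T)\|\geq1/2$ for large $\lambda$, while $\|w(0)\|_\sigma\leq(2\lambda)^\sigma$. The assumed decay gives $1/2\leq C'2^\sigma\lambda^{\sigma-c\rho}$ for all large $\lambda$, and hence $\rho\leq\sigma/c$. \qed

\subsection{Proof of Corollary \ref{c:control}}

The free group is unitary on every $\cH^\sigma$. After replacing $w_0$ by $w_0-e^{-TA}w_1$, we may thus assume $w_1=0$.

For (i), let $\Pi$ be the projection on the frequencies in $[0,\lambda]$. Let $W$ be the operator on $\Pi\cH$ whose quadratic form is $\int_0^T\!\int_{\omega(t)}|\partial_tu|^2$. By \eqref{e:obslow}, $W\geq\gamma T/2$. Take $f=\mathbf 1_{\omega(t)}\partial_tu$, where $u$ is the free wave with initial state $-W^{-1}\Pi w_0$. Duhamel's formula gives $\Pi w(T)=0$, and $\|f\|_{L^2}^2=\langle W^{-1}\Pi w_0,\Pi w_0\rangle\leq2(\gamma T)^{-1}\|w_0\|^2$.

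For (ii), take $f=-a\,\partial_tu$, where $u$ solves \eqref{e:damped} with initial state $w_0$. Then $\|f\|_{L^2}^2\leq\beta\|w_0\|^2/2$ by \eqref{e:energy}, and \eqref{e:decay} bounds the final state. \qed

\subsection{Proof of Theorem \ref{t:nlw}}

Here $\cH=L^2\times L^2$. We write $D^\sigma$ for the domain of $\Lambda^\sigma$ in $L^2(M)$, so that $D^{1/4}=H^{1/4}(M)$. It suffices to treat $\sigma\in(0,1/4]$. Since $H^1\subset L^6$, the map $u\mapsto u^3$ is Lipschitz from bounded subsets of $H^1$ to $L^2$. The energy $\cE=\|w\|^2+\frac12\int_Mu^4$ satisfies
\begin{equation}\label{e:nlenergy}
\cE(t')-\cE(t)=2\int_{t'}^t\!\int_Ma\,|\partial_tu|^2 .
\end{equation}
Hence \eqref{e:nlw} is globally well posed in $\cH$ for $t\geq0$.

\paragraph{Step 1: the path and the linear estimates.} Let $\tilde\chi$ be a Lipschitz profile equal to $1$ on $[0,r]$ and to $0$ on $[2r,\infty)$. Denote by $\tilde a$ and $\tilde U$ the corresponding damping and propagator. By Lemma \ref{l:mean}, both $S_\chi$ and $S_{\tilde\chi}$ are potentials for the paths of Section \ref{s:constr}. We choose the itinerary by applying Lemma \ref{l:select} to both. Then \eqref{e:unif} holds for $U$ and for $\tilde U$.

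The functions $a(t)$ and $\tilde a(t)$ are uniformly Lipschitz on $M$. They are therefore uniformly bounded multipliers on $D^1$, and on $D^\sigma$ by interpolation. Gronwall's lemma gives $\|U(t,t')\|_{\cH^\sigma\to\cH^\sigma}\leq e^{C(t-t')}$. We use this bound first to extend \eqref{e:unif} to all initial times $t'\geq0$. We then interpolate it with the decay estimate, using $\|w\|_{\theta\sigma}\leq\|w\|^{1-\theta}\|w\|_\sigma^\theta$ with $\theta$ small. For each $\sigma\in(0,1/4]$, we obtain $s(\sigma)\in(0,\sigma)$ and $\gamma_\sigma>0$ such that
\begin{equation}\label{e:lin}
\|U(t,t')\|_{\cH^\sigma\to\cH^{s(\sigma)}}+\|\tilde U(t,t')\|_{\cH^\sigma\to\cH^{s(\sigma)}}\leq C_\sigma e^{-\gamma_\sigma(t-t')},\qquad t\geq t'\geq 0.
\end{equation}
We fix $s=s(1/4)$.

We call \emph{limit path} a path on $\R$ which, for some integers $k_j\to\infty$, coincides with $x(k_jL+\cdot)$ on each compact interval for all large $j$. There are only finitely many curves $c_{ij}$, so every sequence $k_j\to\infty$ has a subsequence which defines a limit path. Along a limit path, \eqref{e:lin} holds for all real $t\geq t'$.

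\paragraph{Step 2: the nonlinearity is smoothing.} For an interval $I$ of length $1$ and a state $w=(P^{1/2}u,w_2)$, set
\[
\|w\|_{X(I)}=\sup_I\|w\|+\|u\|_{L^4(I;L^{12})} .
\]
We use the Strichartz estimate of \cite{Kap} if $\partial M=\emptyset$, and of \cite[Theorem 1.1]{BSS} otherwise. It states that if $w'=Aw+(0,f)$ on $I$, then
\begin{equation}\label{e:str}
\|w\|_{X(I)}\leq C\big(\sup_I\|w\|+\|f\|_{L^1(I;L^2)}\big).
\end{equation}
In dimension three, $W^{1,3/2}\subset H^{1/2}\subset D^{1/4}$. Since $\frac12+\frac1{12}+\frac1{12}=\frac23$, the Leibniz rule and H\"older's inequality give, for any three states,
\begin{equation}\label{e:tri}
\|u^{(1)}u^{(2)}u^{(3)}\|_{L^1(I;D^{1/4})}\leq C\prod_{j=1}^3\|w^{(j)}\|_{X(I)} .
\end{equation}
Let $w$ solve \eqref{e:nlw} with energy at most $E$. We apply \eqref{e:str} with $f=-u^3-a\partial_tu$, which belongs to $L^\infty(I;L^2)$, and then \eqref{e:tri}. This gives
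\begin{equation}\label{e:smooth}
\|w\|_{X(I)}\leq C_E\sup_I\|w\|,\qquad\|u^3\|_{L^1(I;D^{1/4})}\leq C_E\sup_I\|w\|^3 .
\end{equation}

\paragraph{Step 3: compactness.} Let $w$ be a solution on $[0,\infty)$. Then
\begin{equation}\label{e:duh}
w(t)=U(t,0)w(0)-\int_0^tU(t,t')(0,u(t')^3)\,dt' .
\end{equation}
The first term tends to $0$ in $\cH$, by \eqref{e:lin} and density. The second is bounded in $\cH^s$, by \eqref{e:lin} and \eqref{e:smooth}. So the trajectory is relatively compact in $\cH$, and its limit points as $t\to\infty$ are bounded in $\cH^s$.

By a diagonal argument, there are integers $k_j\to\infty$ which define a limit path and such that $w((k_j-\nu)L)$ converges for every integer $\nu\geq0$. By continuous dependence on the data, $w(k_jL+\cdot)$ converges locally uniformly on $\R$. The limit solves \eqref{e:nlw} along the limit path and is bounded in $\cH^s$. Its energy is constant and equal to $\lim_{t\to\infty}\cE(t)$. The next lemma therefore shows that $w(t)\to0$.

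\begin{lemma}\label{l:rigid}
Let $w$ solve \eqref{e:nlw} on $\R$ along a limit path $x$. If $w$ has constant energy and is bounded in $\cH^s$, then $w=0$.
\end{lemma}

\begin{proof}
By \eqref{e:nlenergy} and continuity in time, $a(t)\partial_tu(t)=0$ for every $t$. Thus $u$ solves the undamped cubic equation, and
\begin{equation}\label{e:vanish}
\partial_tu(t)=0\quad\text{on }B_g(x(t),4r),\qquad t\in\R .
\end{equation}
We shall prove that $w$ is real analytic in time.

Let $X$ be the complex Banach space of continuous maps $\R\to\cH$ with finite norm $\sup_I\|\cdot\|_{X(I)}$. Let $Y$ be the space of functions with finite norm $\sup_I\|\cdot\|_{L^1(I;D^{1/4})}$. Both suprema are over all intervals of length $1$. By \eqref{e:smooth}, $w\in X$. By \eqref{e:tri}, the map $F$ which sends a state $(P^{1/2}u,w_2)$ to $-u^3$ is a continuous cubic polynomial from $X$ to $Y$. For $f\in Y$, set
\[
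\cK f(t)=\int_{-\infty}^t\tilde U(t,t')(0,f(t'))\,dt' .
\]
By \eqref{e:lin}, $\sup_t\|\cK f(t)\|_s\leq C\|f\|_Y$. Also $z=\cK f$ solves $z'=Az+(0,f-\tilde az_2)$, and this source is bounded by $C\|f\|_Y$ in $L^1(I;D^s)$ for every $I$. Let $\Pi_N=\mathbf 1_{[0,N]}(\Lambda)$ and $Q_N=1-\Pi_N$. These projections commute with $A$. They are bounded on $X$, because $\Pi_N$ has finite rank and smooth range. Applying \eqref{e:str} to $z$ and to $Q_Nz$ gives
\begin{equation}\label{e:K}
\|\cK\|_{Y\to X}\leq C,\qquad\|Q_N\cK\|_{Y\to X}\leq CN^{-s}.
\end{equation}

Consider the translates $w_\vartheta=w(\cdot+\vartheta)$ for $|\vartheta|\leq r/v$. The function $\tilde a(t)$ vanishes outside $B_g(x(t),2r)$, and this ball is contained in $B_g(x(t+\vartheta),4r)$. By \eqref{e:vanish}, $\tilde a(t)\partial_tu(t+\vartheta)=0$. So all these translates solve the cubic equation with the \emph{same} damping $\tilde a$. We write Duhamel's formula from time $t'$ and let $t'\to-\infty$. The term $\tilde U(t,t')w_\vartheta(t')$ tends to $0$, by \eqref{e:lin} with $\sigma=s$. Hence
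\begin{equation}\label{e:fixed}
w_\vartheta=\cK F(w_\vartheta),\qquad|\vartheta|\leq r/v .
\end{equation}
The map $\vartheta\mapsto w_\vartheta$ is continuous into $X$. Indeed, $\|Q_Nw_\vartheta\|_X\leq CN^{-s}$ uniformly in $\vartheta$ by \eqref{e:K} and \eqref{e:fixed}, while $\Pi_Nw$ is Lipschitz in time for each $N$.

Fix $N$ so large that $\|Q_N\cK\,DF(w)\|_{X\to X}\leq1/2$. We apply the holomorphic implicit function theorem to the equation
\[
\zeta=Q_N\cK F(\xi+\zeta),\qquad(\xi,\zeta)\in\Pi_NX\times Q_NX .
\]
Its solutions near $(\Pi_Nw,Q_Nw)$ form the graph $\zeta=\mathcal R(\xi)$ of a holomorphic map. Set $\xi(\vartheta)=\Pi_Nw_\vartheta$. By \eqref{e:fixed} and continuity, $w_\vartheta=\xi(\vartheta)+\mathcal R(\xi(\vartheta))$ for small $\vartheta$. Projecting the undamped equation, we find that $\xi$ solves
\[
\frac{d\xi}{d\vartheta}=A\xi+\Pi_N\big(0,F(\xi+\mathcal R(\xi))\big)\qquad\text{in }\Pi_NX .
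\]
The operator $A$ is bounded on $\Pi_NX$. The map $\Pi_N(0,F(\cdot))$ is a continuous polynomial from $X$ to $\Pi_NX$, because $H^1\subset L^6$. This is therefore an ordinary differential equation with holomorphic right-hand side in a Banach space. It follows that $\xi(\vartheta)$, and hence $w_\vartheta$, is analytic near $\vartheta=0$. Evaluating at an arbitrary time shows that $w:\R\to\cH$ is real analytic.

The limit path passes through every $x_j$. By \eqref{e:vanish}, $\partial_tu$ vanishes on $B_j$ during some interval of time, and hence at all times by analyticity. The balls $B_j$ cover $M$, so $\partial_tu=0$ and $Pu+u^3=0$. Multiplying by $u$ and integrating gives $u=0$.
\end{proof}

\paragraph{Step 4: the rate.} The set of real data with $\|w(0)\|_\sigma\leq R$ is compact in $\cH$. On this set, $\cE(t)$ is a continuous function of $w(0)$ which decreases to $0$ as $t\to\infty$. By Dini's theorem, the convergence is uniform. Set $m_k=\sup_{[k,k+1]}\|w\|$. By \eqref{e:duh}, \eqref{e:lin} and \eqref{e:smooth},
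\[
m_k\leq Ce^{-\gamma_\sigma k}+C\sum_{j=0}^ke^{-\gamma_\sigma(k-j)}m_j^3 ,
\]
where $C$ depends only on $R$ and $\sigma$. The numbers $\mu_k=e^{\gamma_\sigma k/2}m_k$ thus satisfy
\[
\mu_k\leq C+C\sum_{j=0}^ke^{-\gamma_\sigma(k-j)/2}m_j^2\,\mu_j .
\]
By uniform convergence, there is $k_0=k_0(R,\sigma)$ such that $Cm_j^2\leq\frac12(1-e^{-\gamma_\sigma/2})$ for $j\geq k_0$. The terms with $j<k_0$ are bounded in terms of $R$ and $\sigma$. Hence $\max_{j\leq k}\mu_j\leq C_{R,\sigma}+\frac12\max_{j\leq k}\mu_j$ for every $k$. This proves the theorem with $\rho_\sigma=\gamma_\sigma/2$. \qed

\appendix

\section{Proof of Proposition \ref{p:hyp}}\label{a:hyp}

We adapt to a moving ball the nested interval construction of non-dense geodesics (see for example \cite{Dan}). Write $M=G\backslash\mathbb H^n$. There is $N_0$ such that every ball of radius $5$ contains at most $N_0$ points of any orbit of $G$. Choose an integer $q\geq3$ with $2N_0(1+\log q)<q$, and set $\ell=\log q$. We show that (P1) fails for $\e\leq q^{-2}/30$.

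Let $\tilde x$ be a lift of a $v$-path, extended to $[0,\infty)$ as a constant. Fix a point $o$ and a totally geodesic plane through $o$. Let $y_\theta(t)$ be the point of this plane with polar coordinates $(t+1,\theta)$, so that $y_\theta$ is a unit speed geodesic. For $\theta,\theta'\in[0,1]$ and $t\geq0$, the distance $D$ between $y_\theta(t)$ and $y_{\theta'}(t)$ satisfies $\sinh(D/2)=\sinh(t+1)\sin(|\theta-\theta'|/2)$. Therefore
\begin{equation}\label{e:hypdist}
D\leq2e^t|\theta-\theta'|,\qquad\text{and}\qquad|\theta-\theta'|\leq\pi e^{-t}D\quad\text{if }D\leq1 .
\end{equation}

We construct nested closed intervals $I_j$ of length $q^{-j-1}$, starting from $I_0=[0,1/q]$. Given $I_j$, say that $\theta\in I_j$ is \emph{hit} by $\mathsf g\in G$ if $\dist(y_\theta(t),\mathsf g\tilde x(t))<\e$ for some $t\in[j\ell,(j+1)\ell]$.

During this time interval, the points $y_\theta(t)$ with $\theta\in I_j$ stay within distance $2$ of each other, by \eqref{e:hypdist}. Fix $\theta_0\in I_j$, and split the time interval into at most $\ell+1$ pieces of length at most $1$. If $\mathsf g$ hits during the piece which starts at $t_1$, then $\mathsf g\tilde x(t_1)$ lies within distance $5$ of $y_{\theta_0}(t_1)$. So at most $N_0(\ell+1)$ elements of $G$ hit a point of $I_j$.

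Suppose that $\mathsf g$ hits $\theta$ at time $t$ and $\theta'$ at time $t'$. Comparing distances to $o$ gives $|t-t'|\leq2\e+v|t-t'|$, so $|t-t'|\leq4\e$. By the triangle inequality, $\dist(y_\theta(t),y_{\theta'}(t))\leq8\e$. Then \eqref{e:hypdist} gives $|\theta-\theta'|\leq8\pi\e q^{-j}<q^{-j-2}$.

Divide $I_j$ into $q$ equal closed intervals. The angles hit by a given $\mathsf g$ meet at most two of them. Since $2N_0(\ell+1)<q$, one of them contains no angle which is hit, and we call it $I_{j+1}$. For $\theta\in\bigcap_jI_j$, the projection of $y_\theta$ to $M$ never meets $\omega(t)$. \qed

\end{document}
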